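\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmx*}{Theorem~7.1}
\newtheorem*{thmy*}{Theorem~7.3}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\bG}{\mathbf G}
\newcommand{\bV}{\mathbf V}

\title{Cusp-transitive manifolds with every flat torus bundle as cusp section}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension, each flat torus bundle over the circle, whatever its monodromy, is the cusp section of a $1$-cusped hyperbolic manifold. With the same cusp type, any finite group can be made to act simply transitively on the cusps, and there are doubly transitive examples with arbitrarily many cusps. The number of $1$-cusped examples grows superexponentially with the volume.
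\end{abstract}

\maketitle

\section{Introduction}

This paper takes up a problem studied by Rizzi~\cite{Riz} and by Chen and Rizzi~\cite{CR}. Hyperbolic manifolds are complete and of finite volume, and need not be orientable. Such a manifold is \emph{cusp-transitive} if any cusp can be carried to any other by an isometry; the most extreme case is that of a \emph{$1$-cusped} manifold. The \emph{type} of a cusp is its flat section, up to diffeomorphism.

Every closed flat manifold is the type of some cusp of an arithmetic manifold~\cite{LR2,McR}, and the commensurability classes in which this happens are known~\cite{MS}, but these results do not control the other cusps. The problem of prescribing the type of a single cusp goes back to Farrell and Zdravkovska~\cite{FZ}. The first $1$-cusped $4$-manifolds are due to Kolpakov and Martelli~\cite{KM}, see also~\cite{KS}, and in the orientable case the $\eta$-invariant excludes some types~\cite{LR1}. The main theorem of~\cite{CR} is that all ten flat $3$-manifolds are cusp types of cusp-transitive $4$-manifolds. Its proof uses two Coxeter polytopes with no known analogue in higher dimension. Orbifolds with one cusp have been constructed up to dimension $11$~\cite{Sto}, including infinitely many commensurability classes in dimension $5$~\cite{GMZZ}. On the other hand, by Stover~\cite{Sto}, no arithmetic manifold of dimension at least $30$ is cusp-transitive.

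For $f\in \mathrm{GL}_{n-1}(\Z)$ of finite order, let $N_f$ be the mapping torus of $f$ acting on the $(n-1)$-torus. We call these flat $n$-manifolds \emph{flat torus bundles}, and we assume $n\ge3$ throughout. For them we remove the restriction on the dimension, and we reduce the number of cusps to one.

\begin{thm}\label{thm:main}
For every $n\ge 3$ and every $f\in\mathrm{GL}_{n-1}(\Z)$ of finite order, there is a $1$-cusped hyperbolic $(n+1)$-manifold with cusp type $N_f$.
\end{thm}

If $N_f$ is orientable, the orientation cover gives an orientable cusp-transitive manifold with at most two cusps, and by~\cite{LR1} two cannot in general be lowered to one.

Transitivity can also be strengthened by prescribing the action on the cusps.

\begin{thmx*}
Let $G$ be a finite group and $G_0<G$ a cyclic subgroup whose order is prime to that of $f$. There is a hyperbolic $(n+1)$-manifold with all cusps of type $N_f$, on which $G$ acts freely by isometries, whose set of cusps is $G/G_0$ as a $G$-set.
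\end{thmx*}

In particular every number of cusps occurs, and for every $f$ there are doubly transitive examples with arbitrarily many cusps (Corollary~\ref{cor:double}). Moreover, the count of manifolds with pairwise isometric cusps in~\cite[Theorem~7.1]{CR} holds for $1$-cusped manifolds.

\begin{thmy*}
For every $f$ there is $c>0$ such that, for large $V$, there are at least $V^{cV}$ isometry classes of $1$-cusped hyperbolic $(n+1)$-manifolds with cusp type $N_f$ and volume at most $V$.
\end{thmy*}

The manifolds are obtained by cutting an arithmetic manifold along hypersurfaces and regluing, as in the mutations of~\cite{KM,KS}. Our hypersurfaces, however, are not totally geodesic. The main one has \emph{exactly one end}, and a symmetry which induces the $2$-primary part of $f$ on that end; this is what gives access to monodromies that are not squares. We embed many disjoint copies of it, and of a double cover of it, without creating new cusps. For this we combine Wise's special quotients~\cite{Wis} with a variant of the canonical completion of Haglund and Wise~\cite{HW}.

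These results do not cover all flat manifolds. In dimension $3$ the torus bundles are seven of the ten types, namely $E_1,\dots,E_5,B_1,B_2$ in the notation of~\cite{CR}. Nor do we prove density of the cusp metrics. We leave the following open.

\begin{quest}
Is every closed flat manifold the cusp type of a cusp-transitive hyperbolic manifold?
\end{quest}

Section~\ref{sec:fill} collects the facts on Dehn fillings that we need. In Section~\ref{sec:arr} we study sparse arrangements of hyperplanes, and in Section~\ref{sec:wall} we use them to build the hypersurface with one end. Section~\ref{sec:embed} contains the embedding result. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and the other two theorems in Section~\ref{sec:lots}.

\section{Dehn fillings}\label{sec:fill}

Let $G$ be hyperbolic relative to $P_1,\dots,P_k$. A \emph{filling} is a quotient $\bar G=G/\cN$, where $\cN$ is normally generated by subgroups $\cN_j\lhd P_j$. A statement holds for \emph{long} fillings if it holds whenever the $\cN_j$ avoid a certain finite subset of $G\setminus\{1\}$. Given a relatively quasiconvex $H<G$, it holds for \emph{long and $H$-wide} fillings if we require in addition the following: for each maximal parabolic subgroup $B$ of $H$, conjugated into some $P_j$, the set $B\cN_j$ avoids a certain finite subset of $P_j\setminus B$. This is automatic for long \emph{$H$-fillings}, those with $\cN_j\le B$ whenever $B$ is infinite~\cite[Section~3]{GM2}.

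In a hyperbolic lattice, geometrically finite subgroups are relatively quasiconvex~\cite{Hru}. ``Special'' means compact special. We use the following known results.

\begin{thm}\label{thm:known}
With the notation above, the following hold.
\begin{enumerate}
\item[(a)] \cite{Osi,GM1} For long fillings, the groups $P_j/\cN_j$ inject in $\bar G$, which is hyperbolic relative to them.
\item[(b)] \cite[Section~4]{GM2} Fix a finite set $\Phi\subset G\setminus H$. For long and $H$-wide fillings, the image of $H$ is relatively quasiconvex, with peripheral subgroups the images of those of $H$, and it misses the image of $\Phi$.
\item[(c)] \cite[Corollary~6.6, Theorem~D]{GM3} Let $G$ act cocompactly on a $\mathrm{CAT}(0)$ cube complex $X$, so that the infinite cell stabilizers are exactly the conjugates of the $P_j$. For long fillings, $\cN\backslash X$ is a $\mathrm{CAT}(0)$ cube complex. If moreover all $P_j/\cN_j$ are finite or two-ended, then $\bar G$ is hyperbolic and virtually special.
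\item[(d)] \cite{HW,Min} In a virtually special hyperbolic group, quasiconvex subgroups and their double cosets are separable.
\item[(e)] \cite{Wis}, \cite[Corollary~2.8]{AGM} If $G$ is hyperbolic and virtually special, there are finite-index subgroups $\dot P_j<P_j$ such that $\bar G$ is hyperbolic and virtually special whenever $\cN_j\le\dot P_j$ and all $P_j/\cN_j$ are hyperbolic and virtually special.
\item[(f)] \cite[Appendix]{Ago} A quasiconvex subgroup $H$ of a hyperbolic group has finite height. If infinite, it induces a peripheral structure, each member of which has a finite-index subgroup conjugate into $H$. In long $H$-fillings of this structure along finite-index subgroups, the image of $H$ is quasiconvex of smaller height.
\end{enumerate}
\end{thm}

The next lemma is Wise's special quotient theorem~\cite{Wis}, with some subgroups left unfilled.

\begin{lemma}\label{lem:sqt}
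Let $G$ be hyperbolic and virtually special, and hyperbolic relative to two-ended subgroups $P_1,\dots,P_k$. Let $H$ be a quasiconvex subgroup meeting every conjugate of every $P_j$ in a finite group, and let $G'\lhd G$ have finite index. Then $G$ has a residually finite quotient, with kernel in $G'$, in which $H$ has finite image and every $P_j$ injects.
\end{lemma}
\begin{proof}
We induct on the height of $H$; if $H$ is finite, take $G$ itself. Otherwise, by the hypothesis on $H$, the peripheral structure of (f) and the $P_j$ together form an almost malnormal family of quasiconvex subgroups, hence a peripheral structure. Fill the former subgroups along deep finite-index normal subgroups contained in $G'$, and the $P_j$ along the trivial subgroup. By residual finiteness, this can be made an arbitrarily long $H$-filling. By (a), (b) and (e) the quotient satisfies the hypotheses again, and by (f) the height has dropped.
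\end{proof}

\section{Some arrangements}\label{sec:arr}

We fix $f$ and some notation for the rest of the paper. Put $A=\Z^{n-1}$, give $E_0=A\otimes\Q$ a rational $f$-invariant inner product, and let $E=E_0\perp\Q e$ with $|e|=1$. Write $z$ for the coordinate along $e$, and $r$ for the reflection $z\mapsto -z$. Write
\[
f=f_2h^2,\qquad F=\langle f_2,r\rangle<\mathrm O(E),
\]
where $f_2$ and $h$ are powers of $f$, of $2$-power order and odd order respectively.

Let $\bV$ be the orthogonal sum of $E$ and a rational hyperbolic plane. It defines $\HH=\HH^{n+1}$, which we view as the upper half-space over $E\otimes\R$. The group $\bG$ of rational isometries of $\HH$ contains $E\rtimes \mathrm O(E)$ and is transitive on the set $E\cup\{\infty\}$ of \emph{cusp points}. We identify a vector $a\in E$ with the translation $t_a$. Fix an $F$-invariant integral lattice in $\bV$, with principal congruence subgroups $\Gamma(q)<\bG$. An \emph{arithmetic group} is a subgroup of $\bG$ commensurable with these. For $q\ge3$ the group $\Gamma(q)$ is torsion-free and its cusp stabilizers consist of translations. Stabilizers are denoted by subscripts.

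\subsection{Sparse arrangements}
An \emph{arrangement} is a finite union of orbits of rational hyperplanes under an arithmetic group. It is locally finite. The cusp points are the centers of an invariant system of disjoint horoballs, which we always take so small that each meets only the members through its center. A \emph{pencil} is the set of all members through a cusp point that are parallel to a given one. An arrangement is \emph{full} if at each cusp point it has pencils in $n$ independent directions.

A \emph{chamber} is the closure of a complementary component. It is convex, its stabilizer is cocompact on the part outside the horoballs, and inside a horoball it is the vertical cone over a Euclidean polyhedron, its \emph{section}.

\begin{defn}
An arrangement is \emph{$(\mu,R)$-sparse} if the members meeting any ball of radius $R$ can be divided into at most $\mu$ sets, each a singleton or part of a pencil.
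\end{defn}

In this case a ball of radius $R$ meets at most $2\mu$ facets of any chamber. The same is true for chambers of subarrangements.

\begin{lemma}\label{lem:thin}
For every arrangement $\cH$ there is $\mu$ with the following property. Given $R>0$, a member $H_0\in\cH$ and a compact set $B$, there is a $(\mu,R)$-sparse subarrangement that meets every pencil of $\cH$, contains $H_0$, and has no other member meeting $B$.
\end{lemma}
\begin{proof}
Choose integral normal vectors, in finitely many orbits, and an integer $q$ greater than twice their norms $v\cdot v$. Let $\Gamma\le\Gamma(q)$ be an arithmetic group preserving $\cH$. Call its orbits in $\cH$ \emph{colors}, and let $\mu$ be their number.

If $v'\in\Gamma v$, then $v\cdot v'\equiv v\cdot v \pmod q$. Hence the members of a color are disjoint and invariantly co-oriented, and parallel ones are co-oriented coherently. Counting signed crossings, as in~\cite{Mil}, gives each color an integer level function $\lambda$ with
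\[
\lambda(\gamma H)=\lambda(H)+\psi(\gamma)
\]
for a homomorphism $\psi\colon\Gamma\to\Z$. A translation at a cusp point of $H$ lies in $\ker\psi$ exactly when it preserves $H$.

Consider the pairs of distinct members of one color that both meet $B$, or both meet a ball of radius $R$ not contained in a horoball. They form finitely many $\Gamma$-orbits. So we can choose $q'$ and $b$ such that the members of each pair lie in different orbits of $\Gamma'=\Gamma\cap\Gamma(q')$ and have levels differing by less than $b$. Number the $\Gamma'$-orbits, take a large prime $p$ and a residue $a$ for each color, and keep a member $H$ of the $i$-th orbit if
\[
\lambda(H)\equiv ib+a\pmod p.
\]
The result is invariant under a finite-index subgroup, and contains none of the above pairs. It is therefore $(\mu,R)$-sparse, because the members of one color meeting a horoball lie in a pencil. Up to $\Gamma'$ there are finitely many pencils, so for large $p$ each contains a member with a transverse translation in $\Gamma'$ on which $\psi$ is nonzero modulo $p$. Thus every pencil is met. Finally, choose the residues so that $H_0$ is kept, and no member of another color meeting $B$ is kept; we may assume that $B$ meets $H_0$.
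\end{proof}

\begin{rem}\label{rem:rho}
Take the homomorphisms $\psi$ of $n$ independent hyperplanes through $\infty$. A linear combination of them is a homomorphism $\rho$ from an arithmetic group to $E$ with $\rho(t_a)=a$ for all its translations $t_a$ at $\infty$. After passing to a finite-index subgroup normalized by $F$ and averaging, $\rho$ is $F$-equivariant.
\end{rem}

The following is in the spirit of the convex combination theorem of~\cite{BC}.

\begin{lemma}\label{lem:qc}
For every $\mu$ there are $R$ and $c$ with the following property. If a family of closed convex subsets of $\HH$ has connected union $Z$, and every ball of radius $R$ meets at most $\mu$ of them, then $Z$ is $c$-quasiconvex.
\end{lemma}
\begin{proof}
Join two points of $Z$ by a shortest path $\alpha$ in the closed $1$-neighborhood of $Z$. The $1$-neighborhood of each convex set is convex, so it meets $\alpha$ in a geodesic subarc. Hence a subpath $\alpha'$ of length at most $R-1$ consists of at most $\mu$ geodesic segments, each within distance $1$ of one convex set. Except near its endpoints, such a segment is within distance $1/2$ of $Z$.

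Suppose that two of the segments stayed within distance $D$ along a length that is large in terms of $D$. They would then contain points within $1/2$ of $Z$ and of each other, but far apart along $\alpha$. This would give a shortcut. Now approximate the at most $\mu+1$ vertices of $\alpha'$ by a tree. Any two segments overlap there by an amount bounded in terms of $\mu$, so the length of $\alpha'$ exceeds the distance between its endpoints by a constant depending only on $\mu$. For large $R$, the local-to-global principle makes $\alpha$ a uniform quasigeodesic, and the Morse lemma applies.
\end{proof}

\subsection{A cube complex}
We need an action that is relatively geometric in the sense of~\cite{EG}. We obtain it by the method of~\cite{BW,EG}, with boundaries of chambers as walls. We use the coarse Helly property of $\HH$: finitely many uniformly quasiconvex sets, pairwise at bounded distance, all come within a bounded distance of one point, and the bound does not depend on their number.

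\begin{prop}\label{prop:cube}
Every arithmetic group $\Gamma$ acts cocompactly on a $\mathrm{CAT}(0)$ cube complex $X$ so that:
\begin{enumerate}
\item[(i)] hyperplane stabilizers are convex cocompact, and finite subgroups fix vertices;
\item[(ii)] each cusp point $u$ has a vertex $v_u$ with stabilizer $\Gamma_u$, and all other cells have finite stabilizers;
\item[(iii)] there is an equivariant continuous map $\kappa\colon\HH\to X$ sending a small horoball at each $u$ to $v_u$;
\item[(iv)] if $K<\Gamma$ is geometrically finite, every $K$-cocompact subset of $X$ lies in a $K$-cocompact convex subcomplex.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\xi\neq\eta$ be points of $\partial\HH$. Choose a rational hyperplane $H_0$ crossing the line $\xi\eta$ at a point $o$, and a full arrangement containing it. Apply Lemma~\ref{lem:thin}, with $R$ and $c$ given by Lemma~\ref{lem:qc} for $2\mu$, and with $B$ a very large ball about $o$. Let $C$ be a chamber containing $o$, and $Z$ the component of $\partial C$ through $o$. Then $Z$ is $c$-quasiconvex and agrees with $H_0$ in $B$. So every segment from $o$ to $Z$ makes a very small angle with $H_0$, and $Z$ strictly separates $\xi$ from $\eta$.

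The sections of $C$ are compact. Truncating $C$ by very small horoballs turns $Z$ into a connected hypersurface which still strictly separates $\xi$ from $\eta$ and has cocompact stabilizer. It is quasiconvex, since a segment of $C$ with endpoints outside a horoball penetrates it to bounded depth. Call it a \emph{wall}. Its stabilizer in $\Gamma$ is convex cocompact.

Every line has a $\Gamma$-translate meeting a fixed compact set. By compactness, finitely many orbits of walls therefore separate all pairs of points of $\partial\HH$. Let $X$ be the cubical subdivision of the dual cube complex~\cite{Sag}; then (i) holds. Crossing walls intersect. By the Helly property and local finiteness there are finitely many orbits of families of pairwise crossing walls, so the action is cocompact.

A small horoball at $u$ misses all walls and defines $v_u$. A loxodromic element has unbounded orbits in $X$, since a wall separates its fixed points. So an infinite cell stabilizer contains a translation at some cusp point $u$. If such a translation fixed a vertex other than $v_u$, a power of it would preserve a hyperplane between the two, contradicting (i). This proves (ii). Finite subgroups have nonempty contractible fixed sets in $X$, so $\kappa$ extends equivariantly from the horoballs to $\HH$.

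For (iv), enlarge the subset to a connected $K$-cocompact subcomplex. Its convex hull is crossed by the same hyperplanes, which form finitely many $K$-orbits. The corresponding walls are thus at bounded distance from the convex hull in $\HH$ of a $K$-orbit. By the Helly property, any pairwise crossing family of them passes near one point of this hull, at bounded depth in the horoballs. The group $K$ is cocompact on the set of such points. Hence there are finitely many $K$-orbits of such families, and so of maximal cubes.
\end{proof}

\section{A hypersurface with one end}\label{sec:wall}

The $2$-group $\langle f_2\rangle$ fixes a nonzero element of $\frac12A/A$. So there is an $f_2$-invariant lattice $A^+\subset E_0$ containing $A$ with index two. Let $\epsilon\colon A^+\to\Z/2$ be the quotient map. The goal of this section is the following.

\begin{prop}\label{prop:wall}
Let $\Delta$ be an arithmetic group. There are an integer $m$, a finite-index subgroup $\Gamma_1<\Delta$ that contains $mA$ and is normalized by $F$, a torsion-free geometrically finite group $K<\Gamma_1\langle r\rangle$, and a connected, co-oriented, properly embedded hypersurface $\tilde S\subset\HH$ preserved by $K$ and $f_2$, with the following property. For every large power $\ell$ of $3$ there is a finite-index subgroup $L\lhd K$, normalized by $f_2$, such that:
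\begin{enumerate}
\item[(W1)] $S=\tilde S/L$ has exactly one end, which is the quotient by $\ell mA$ of the part of the hyperplane $\{z=m/2\}$ near $\infty$;
\item[(W2)] $S^0=\tilde S/(L\cap\Gamma_1)$ has exactly two ends, at cusp points inequivalent under $L\cap\Gamma_1$;
\item[(W3)] every parabolic fixed point of $K$ has the form $u=\gamma\infty$ with $\gamma\in\Gamma_1$, the group $\gamma^{-1}K_u\gamma$ is a lattice of translations in a subspace $U\subset E_0$, and $\gamma^{-1}L_u\gamma=U\cap \ell mA$.
\end{enumerate}
\end{prop}

The hypersurface will be a boundary component of a truncated chamber, whose section at $\infty$ is a slab.

\subsection{The arrangement}\label{sec:41}
Call a linear hyperplane $D\subset E$ \emph{admissible} if $D\cap A^+\subset A$. In particular $E_0$ is not admissible.

\begin{lemma}\label{lem:adm}
There is a full $F$-invariant arrangement whose members through $\infty$ all have admissible directions.
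\end{lemma}
\begin{proof}
We work in the projective space of $\bV\otimes\Q_2$. Let $u_0$ be the isotropic line of $\infty$. Call $v\perp u_0$ \emph{good} if the functional it defines on $A^+$ is a nonzero multiple of a $\Z_2$-valued functional reducing to $\epsilon$. This is a nonempty open condition in $u_0^\perp$, and a good rational vector is normal to an admissible direction. The set $\mathcal B$ of the other points of $u_0^\perp$ is closed and $F$-invariant, and contains no hyperplane $u^\perp$. By compactness the same holds for its $2^{-j}$-neighborhood $\mathcal B_j$ when $j$ is large, and $\mathcal B_j$ is invariant under $\Gamma(2^j)$. For one $u$ in each $\Gamma(2^j)$-orbit of cusp points, choose rational vectors of positive norm in $u^\perp\setminus\mathcal B_j$ that span $u^\perp$. Take the orbits of their hyperplanes under $\Gamma(2^j)F$.
\end{proof}

Thin out this arrangement by Lemma~\ref{lem:thin}, and let $\cH$ be the union of the $F$-translates of the result. Also thin out the $\Gamma(1)$-orbit of $\{z=0\}$, keeping that hyperplane, and call the result $\cE'$. Since $\mu$ does not depend on $R$, we can choose $R$ so that Lemma~\ref{lem:qc} gives a constant $c$ with this property:
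\begin{itemize}
\item[(QC)] every connected union of facets of a chamber of a subarrangement of $\cH\cup\cE'$ is $c$-quasiconvex.
\end{itemize}

Choose a finite-index subgroup $\Delta'<\Delta\cap\Gamma(3)$ that is normalized by $F$, preserves $\cH$ and $\cE'$, and carries the homomorphism $\rho$ of Remark~\ref{rem:rho}. Put
\[
T=m(A^+\oplus\Z e),\qquad H_+=\{z=m/2\}.
\]
Here $m$ is such that $\frac12T\subset\Delta'$, and is so large that every point of height at least $m/2$ is at distance greater than $c$ from every member of $\cH\cup\cE'$ not through $\infty$. Note that $H_+\in\cE'$. Set
\[
\Gamma_1=\rho^{-1}(T)\cap\Gamma(q)T,\qquad \cE=\Gamma_1H_+\subset\cE'.
\]
If $q$ is sufficiently divisible, comparing normal vectors modulo $q$ shows that the members of $\cE$ through $\infty$ are just the $T$-translates of $H_+$. The stabilizer of $\infty$ in $\Gamma_1$ is $T$, the arrangement $\cE$ is $F$-invariant, and $\rho$ extends to a retraction $\Gamma_1\rtimes F\to T\rtimes F$.

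\subsection{Deleting the hyperplanes through one cusp}
Let $\cV_D$ be the pencils of $\cH$ at $\infty$, indexed by their directions $D$, and let $d$ be their number. We want to delete them equivariantly without emptying the pencils at other cusps.

\begin{lemma}\label{lem:del}
For each $D$ there is a finite-index subgroup $\Gamma_D<\Gamma_1$, containing $T$ and the normal closure of $3^iT$ for some $i$, with the following property. If two out of $d+1$ consecutive members of a pencil of $\cH$ lie in $\Gamma_D\cV_D$, then the pencil is $\gamma\cV_D$ with $\gamma\in\Gamma_D$. The subgroups can be chosen so that $g\Gamma_Dg^{-1}=\Gamma_{gD}$ for $g\in F$.
\end{lemma}
\begin{proof}
Let $\delta$ be the least Euclidean distance between members of $\cV_D$. If $\gamma\infty\ne\infty$, then $|\gamma x-\gamma\infty|=\varrho^2/|x-\gamma^{-1}\infty|$, where $\varrho$ is the radius of the isometric sphere of $\gamma$. Choose $k$ so that $\varrho\le\delta/3$ for all such $\gamma\in\Gamma(3^k)$. Let $J$ be generated by $T$ and the stabilizers in $\Gamma_1\cap\Gamma(3^k)$ of the members of $\cV_D$.

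Every member of $J\cV_D$ can be written as $\gamma_1\cdots\gamma_tH_{t+1}$, where $H_j\in\cV_D$, $H_j\ne H_{j+1}$, and $\gamma_j$ is in the above stabilizer of $H_j$ and moves $\infty$. If $t\ge1$, induction with the formula above shows that its ideal boundary lies within $\delta/3$ of $\gamma_1\infty\in\partial H_1$. So it can share an ideal point with $H\in\cV_D$ only if $H=H_1$, and then applying $\gamma_1^{-1}$ gives $t=1$. Therefore:
\begin{itemize}
\item[($\ast$)] two members of $J\cV_D$ with a common ideal point lie in one pencil $\gamma\cV_D$ with $\gamma\in J$.
\end{itemize}

Next, $J$ is geometrically finite. Apply $(\gamma_1\cdots\gamma_j)^{-1}$, with $0<j<t$, to the line from $\infty$ to $\gamma_1\cdots\gamma_t\infty$. Its endpoints move to within $\delta/3$ of $\partial H_j$ and of $\partial H_{j+1}$, so it reaches height $\delta/6$. The original line thus passes uniformly close to the horoball at each $\gamma_1\cdots\gamma_j\infty$, and consecutive centers lie on a common member of $J\cV_D$. It follows that the convex hull of the limit set lies in a bounded neighborhood of the union of $J\cV_D$ and the horoballs at $J\infty$. This neighborhood has finite volume modulo $J$, which suffices by~\cite{Bow}.

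It also follows that a parabolic fixed point $u\notin J\infty$ of $J$ lies on a member of $J\cV_D$, unique by ($\ast$). The group $J_u$ preserves this member, and contains the $3^k$-th powers of all translations of $(\Gamma_1)_u$ along it. So the maximal parabolic subgroups of $J$ at points of $\Gamma_1\infty$, conjugated into $T$, are closed in the pro-$3$ topology. We can therefore make a long and $J$-wide filling of $\Gamma_1$ using $3^iT$ at $\infty$, and finite-index subgroups at the other cusps. By Proposition~\ref{prop:cube} and Theorem~\ref{thm:known}(b)--(d), any finite subset of $\Gamma_1\setminus J$ is avoided by a finite-index subgroup that contains $J$ and the normal closure of some $3^iT$.

Consider the pairs $(H,H')$ with $H\in\cV_D$, and with $H'\neq H$ at most $d$ steps from $H$ in a pencil that is not a $J$-translate of $\cV_D$. They lie in finitely many $J$-orbits. By ($\ast$) we have $H'\notin J\cV_D$, so $\{\gamma\in\Gamma_1:\gamma H'\in\cV_D\}$ lies in finitely many cosets $J\gamma\ne J$. Choose $\Gamma_D\supset J$ avoiding all these cosets. It has the required property.

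Finally, replace $\Gamma_D$ by $\bigcap_{g\in F}g^{-1}\Gamma_{gD}g$. The property survives, because a pencil $\gamma\cV_D$ determines the coset $\gamma T$.
\end{proof}

Let $\Gamma^*=\bigcap_D\Gamma_D$, and consider the $\Gamma^*F$-invariant arrangement
\[
\cH^*=\cE\cup\Bigl(\cH\setminus\bigcup_D\Gamma^*\cV_D\Bigr).
\]
By the pigeonhole principle, a pencil of $\cH$ can be deleted entirely only if it is $\gamma\cV_D$ with $\gamma\in\Gamma_D$. So a section of a chamber of $\cH^*$ at a cusp point $u$ is of one of three kinds.
\begin{enumerate}
\item If $u\in\Gamma^*\infty$, it is a slab between two members of $\cE$.
\item If $u\notin\Gamma_1\infty$, it is compact.
\item If $u=\gamma\infty$ with $\gamma\in\Gamma_1\setminus\Gamma^*$, then $\gamma\notin\Gamma_D$ for some $D$, and part of $\gamma\cV_D$ survives. In the coordinates given by $\gamma$, the section is the product of a compact polytope of dimension at least $2$ and the real span of a subspace $U\subset E_0\cap D$. In particular $U\cap A^+\subset A$.
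\end{enumerate}

\subsection{The hypersurface}
\begin{proof}[Proof of Proposition~\ref{prop:wall}]
Let $C$ be the chamber of $\cH^*$ with section $|z|\le m/2$ at $\infty$. Let $Z$ be the component of $\partial C$ containing the facet on $H_+$. It does not contain the facet on $rH_+$. Otherwise a connected union of facets not through $\infty$ would meet both. A geodesic between the two reaches height $m/2$, so (QC) would contradict the choice of $m$.

Remove from $C$ the horoballs of kinds (2) and (3), and let $\tilde S$ be the boundary component containing the top of $H_+$, co-oriented outwards. Sections of these kinds have connected boundary. So $\tilde S$ is obtained from $Z$ by replacing its vertical parts at these cusp points with horospherical caps.

Extend $\epsilon$ to $T$ by $\epsilon(m(a+ke))=\epsilon(a)$. The group
\[
P=\{t_a\,r^{\epsilon(a)}:a\in T\}
\]
is torsion-free and normalized by $f_2$. Hence so is $\Gamma^\epsilon=\rho^{-1}(P)\cap\Gamma^*F$. Let $K$ be the subgroup of $\Gamma^\epsilon$ preserving $C$ and $\tilde S$. The isometry $f_2$ preserves both and normalizes $K$. By (QC) the set $Z$ is quasiconvex, and its bounded neighborhoods have finite volume modulo $K$. So $K$ is geometrically finite, and $Z$ enters the horoball at each of its parabolic fixed points.

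A \emph{flag} consists of a point of $\Gamma^*\infty$, a member of $\cE$ through it, and a side of that member. The group $\Gamma^*\cap\ker\rho$ is transitive on $\Gamma^*\infty$, and $P$ is transitive on the flags at $\infty$, with stabilizer $mA$. A flag determines a chamber and a component of its truncated boundary. Hence $K$ is transitive on the flags belonging to $\tilde S$, and $K_\infty=mA$. Since $K$ is cocompact on the part of $\tilde S$ outside the horoballs, $\tilde S/K$ has exactly one end.

The $E_0$-component of $\rho$ is a homomorphism $K\to mA^+$. Let $L$ be the preimage of $\ell mA^+$. As $\ell$ is odd, $mA$ surjects onto $mA^+/\ell mA^+$ with kernel $\ell mA$. This proves (W1).

If $L$ were contained in $\Gamma_1$, this homomorphism would map $L$ to $\ell mA$. The compact manifold obtained by removing the end of $S$ would then retract onto its boundary torus, which is impossible in mod $2$ homology. So $L\cap\Gamma_1$ has index two in $L$. It contains $L_\infty$, and (W2) follows.

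At points of kind (1) we have proved (W3), with $U=E_0$. Points of kind (2) have trivial stabilizer in $K$. Let $u=\gamma\infty$ be a parabolic fixed point of kind (3), with $\gamma\in\ker\rho$. Then $\gamma^{-1}K_u\gamma$ is a subgroup of $P$ preserving the section. Suppose it contained $t_ar$. Squaring shows that the $E_0$-component of $a$ lies in $U\cap mA^+\subset mA$, contradicting $\epsilon(a)=1$. Hence
\[
U\cap 3^imA\ \subset\ \gamma^{-1}K_u\gamma\ \subset\ U\cap mA,
\]
where the first inclusion comes from Lemma~\ref{lem:del}, with $i$ large enough for all $D$. This gives (W3) for $\ell\ge3^i$.
\end{proof}

\section{Embedding the hypersurfaces}\label{sec:embed}

\subsection{The models}
Fix $q>2n$ and a finite-index subgroup $\Gamma_0<\Gamma(q)$ that is normalized by $r$ and has trivial spinor norm. Put $\Gamma=\Gamma_0\langle r\rangle$. Choose $g_1=1,g_2,\dots,g_k\in\bG$ so that the points $g_j\infty$ represent the $\Gamma$-orbits of cusp points. We call these orbits \emph{classes}, and put $P_j=\Gamma_{g_j\infty}$.

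We may assume that the linear parts of $g_j^{-1}P_jg_j$ lie in $\langle r\rangle$. Indeed, the elements of $P_j\setminus\Gamma_0$ have a common linear part, which is an involution. Comparing traces modulo $q$ shows that it is a reflection. It has the spinor norm of $r$, so it is conjugate to $r$ in $\mathrm O(E)$ by Witt's theorem.

Apply Proposition~\ref{prop:wall} to $\Delta=\bigcap_g g^{-1}\Gamma_0g$, where $g$ ranges over $g_1,\dots,g_k,h$. Our \emph{models} are $S$ and the isometric copies $gS^0$ of $S^0$, for these $g$. We write them as $\tilde S_i/L_i$, with $L_i\lhd K_i<\Gamma$. Here $K_i$ is $K$ or $g(K\cap\Gamma_1)g^{-1}$, so it does not depend on $\ell$. Both ends of $g_jS^0$ have class $j$, and the ends of $S$ and $hS^0$ have class $1$.

Let $\bar\Gamma=\Gamma/\cN$ be the filling along the subgroups $g_j(\ell mA)g_j^{-1}\lhd P_j$. We have $\cN<\Gamma_0$, and the filling is long when $\ell$ is large. By (W3), at every cusp point $u$,
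\begin{equation}\label{eq:sat}
(L_i)_u=\{t\in\cN_u: \text{some positive power of $t$ lies in }K_i\}.
\end{equation}

Let $X$ and $\kappa$ be given by Proposition~\ref{prop:cube} for $\Gamma$. Choose $K_i$-cocompact convex subcomplexes $Y_i\supset\kappa(\tilde S_i)$. For a vertex $v$ of $Y_i$, let $B_v$ be the set of points of $\tilde S_i$ that $\kappa$ maps to the open star of $v$. By an \emph{edge at $v$} we mean an edge of $Y_i$ issuing from $v$, and $s(\alpha)$ is the hyperplane of $X$ dual to an edge $\alpha$. Note that $(L_i)_v<\cN$, by \eqref{eq:sat} and because $L_i$ is torsion-free.

\begin{lemma}\label{lem:local}
For large $\ell$ there is a finite-index normal subgroup $\Gamma'\lhd\Gamma$, with $\cN<\Gamma'<\Gamma_0$, such that the following hold for all $\gamma\in\Gamma'$ and all vertices $v$ of all $Y_i$.
\begin{enumerate}
\item[(L1)] If $\alpha,\alpha'$ are edges at $v$ and $\gamma s(\alpha)$ equals (respectively, crosses) $s(\alpha')$, then some $(L_i)_v$-translate of $\alpha$ equals (respectively, spans a square with) $\alpha'$.
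\item[(L2)] If $\gamma v=v$ and $\gamma B_v$ meets $B_v$, then $\gamma\in L_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Theta_v$ be the set of $t\in(\Gamma_0)_v$ such that $tB_v$ meets $B_v$, or $t\alpha$ equals or spans a square with $\alpha'$ for some edges $\alpha,\alpha'$ at $v$. It has no nontrivial element unless $v=v_u$. In that case it consists of translations, and is a finite union of cosets of $(K_i)_u$. Indeed, this group has finitely many orbits of edges at $v$, each edge has finite stabilizer and lies in finitely many squares, and the vertical projection of $B_v$ from $u$ is bounded modulo $(K_i)_u$. The set $\Theta_v$ does not depend on $\ell$. So for large $\ell$ every element of $\Theta_v\cap\cN$ lies in the rational span of $(K_i)_u$, and then in $L_i$ by \eqref{eq:sat}. There are only finitely many $v$ to consider, up to $K_i$.

This proves (L2) for $\gamma\in\cN$. For (L1) with $\gamma\in\cN$, recall that $\cN\backslash X$ is $\mathrm{CAT}(0)$. So the images of $\alpha$ and $\alpha'$ there coincide or span a square. Lifting, the same is true of $t\alpha$ and $\alpha'$ for some $t\in\cN_v$, and $t\in\Theta_v\cap\cN\subset L_i$.

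Now fix $\ell$. Up to $L_i$, and up to moving $\alpha$ by $(L_i)_v$, there are finitely many triples $(v,\alpha,\alpha')$. If a conclusion of (L1) fails for one of them, the elements of $\Gamma$ satisfying the corresponding hypothesis form finitely many double cosets of hyperplane stabilizers, disjoint from $\cN$. By Theorem~\ref{thm:known}(b)--(d), a finite quotient of $\bar\Gamma$ separates them from the identity. We can also separate from the identity the finite images of the sets $\Theta_v\setminus\cN$. Let $\Gamma'$ be the intersection of $\Gamma_0$ with the kernel.
\end{proof}

By Klein's combination theorem there is a convex cocompact group $H<\Gamma_0$ containing a conjugate of a finite-index subgroup of every hyperplane stabilizer. Fix $\ell$ so large that Lemma~\ref{lem:local} holds and Theorem~\ref{thm:known}(b) applies to $H$. The image of $P_1$ in $\bar\Gamma$ is separable and of infinite index, so we may assume that $\Gamma'\backslash\HH$ has at least five cusps of class $1$. We may also assume that the torsion of the image of each $P_j$ in $\bar\Gamma$ survives in $\Gamma/\Gamma'$.

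Lemma~\ref{lem:sqt}, applied to $\bar\Gamma$, now gives a sequence of finite quotients $Q=\Gamma/\Gamma''$ with $\cN<\Gamma''<\Gamma'$. In them \emph{the hyperplane stabilizers have images of bounded order, while the orders of the images of the $P_j$ tend to infinity}. Put
\[
M_Q=\Gamma''\backslash\HH=\Gamma\backslash(\HH\times Q).
\]
Each cusp section of $M_Q$ is a torus. In the coordinates given by an element of $\Gamma g_j$, the function $z$ fibers it over a circle, with fiber $\TT=(E_0\otimes\R)/\ell mA$. The identification of a fiber with $\TT$ is well defined up to translation. The lengths of the circles tend to infinity along the sequence. A \emph{band} is the preimage of an arc.

\subsection{Changing the cover}
We now modify $M_Q$ away from its cusps.

\begin{prop}\label{prop:embed}
There is $w>0$, independent of $Q$, with the following property. Take finitely many copies of the models. Assign to their ends pairwise disjoint bands of width $w$ in cusps of $M_Q$ of the same classes, and prescribe the co-orientations of the ends of class $1$. Then there is a possibly disconnected hyperbolic manifold, with the same cusps as $M_Q$, in which the copies are disjointly embedded by local isometries of their neighborhoods. Each end lies over a fiber of its band, with the prescribed co-orientation.
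\end{prop}
\begin{proof}
We index the copies by $a$, and write $\tilde S_a,L_a,Y_a$ for the data of their models.

\emph{Step 1: choosing positions.} For vertices $v\in Y_a$ and $v'\in Y_{a'}$, let $\Xi(v,v')$ be the set of $\gamma\in\Gamma$ such that
\begin{itemize}
\item $\gamma s(\alpha)$ equals or crosses $s(\alpha')$, for some edges $\alpha$ at $v$ and $\alpha'$ at $v'$; or
\item $\gamma v=v'$ and $\gamma B_v$ meets $B_{v'}$.
\end{itemize}
Up to multiplication by $(L_a)_v$ and $(L_{a'})_{v'}$, which lie in $\cN$, this set consists of finitely many double cosets of hyperplane stabilizers and finitely many further elements. So the size of its image in $Q$ is bounded independently of $Q$.

We look for $L_a$-equivariant maps $x_a\colon Y_a^{(0)}\to Q$ such that:
\begin{itemize}
\item[($\ast\ast$)] if $\gamma\in\Xi(v,v')$ and $\gamma x_a(v)=x_{a'}(v')$, then $a=a'$ and $v'=kv$ for some $k\in L_a$.
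\end{itemize}
Note that then $k^{-1}\gamma\in\Gamma''$. Fix representatives for the vertex orbits of each model. Their stabilizers act trivially on $Q$, so the values of $x_a$ on them can be chosen freely.

The value at the vertex $v_u$ of an end determines a co-oriented fiber in a cusp of $M_Q$. Multiplying the value by a fixed transverse translation in $\Gamma_u$ moves the fiber by a fixed step. In class $1$, a conjugate of $r$ in $\Gamma_u$ reverses the co-orientation. Hence, given $\nu$, if $w$ is large we can pick for each end a list of $\nu$ values giving the required band and co-orientation. For the other representatives of a copy, use the list of one of its ends. For a fixed representative of a model, the lists of different copies are disjoint.

Form a graph on the formal disjoint union of all the lists. Join two entries of different lists if choosing both would violate ($\ast\ast$). The degrees are bounded independently of $\nu$, of $Q$ and of the number of copies. By Alon~\cite{Alo}, if a graph of maximum degree $b$ is partitioned into sets of size at least $25b$, some independent set meets all of them. So a fixed large $\nu$ gives ($\ast\ast$) on representatives, and then in general by equivariance.

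\emph{Step 2: involutions.} Let $\alpha$ be an edge of $Y_a$ from $v$ to $v'$, and let $\gamma\in\Gamma$. We say that the hyperplane $s=\gamma s(\alpha)$ \emph{marks} the point $\gamma x_a(v)\in Q$, and set
\[
\sigma_s(\gamma x_a(v))=\gamma x_a(v').
\]
Let $\sigma_s$ fix the points that $s$ does not mark. Replacing $(\gamma,\alpha)$ by $(\gamma k^{-1},k\alpha)$, with $k\in L_a$, changes nothing.

Suppose that equal or crossing hyperplanes $s_1,s_2$ mark the same point, by means of $(\gamma_1,\alpha_1)$ and $(\gamma_2,\alpha_2)$. By ($\ast\ast$), after one such replacement the two edges start at the same vertex of the same copy, and $\gamma_2^{-1}\gamma_1\in\Gamma''$. By (L1), after a further replacement by an element of $\cN$, they are equal or span a square, respectively.

For $s_1=s_2$ this shows that $\sigma_{s_1}$ is a well-defined involution. For crossing hyperplanes, both mark the four points given by the corners of the square, and the two involutions act on these as the two reflections of the square. So the set of points marked by both is invariant under both involutions, and they commute on it. On its complement they have disjoint supports. Hence $\sigma_{s_1}$ and $\sigma_{s_2}$ commute. By construction $\sigma_{\gamma s}=\gamma\sigma_s\gamma^{-1}$.

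\emph{Step 3: the new cover.} Let $\Omega$ be the set of maps $y\colon X^{(0)}\to Q$ such that $y(v')=\sigma_sy(v)$ for every edge $vv'$ dual to a hyperplane $s$. Since $X$ is simply connected and the involutions of crossing hyperplanes commute, evaluation at any vertex $v$ is a bijection $\Omega\to Q$. The group $\Gamma$ acts on $\Omega$ by $(\gamma y)(v)=\gamma\, y(\gamma^{-1}v)$, and evaluation at $v$ is $\Gamma_v$-equivariant. Finite subgroups fix vertices and act freely on $Q$, so
\[
M'=\Gamma\backslash(\HH\times\Omega)
\]
is a manifold. Evaluation at the vertices $v_u$ identifies its cusps with those of $M_Q$.

Each $x_a$ extends uniquely to an element $y_a\in\Omega$, which is fixed by $L_a$. So $p\mapsto[p,y_a]$ is a proper map $\tilde S_a/L_a\to M'$, with the ends in the required positions.

Suppose that $\gamma p=p'$ and $\gamma y_a=y_{a'}$, with $p\in\tilde S_a$ and $p'\in\tilde S_{a'}$. Choose $v$ with $p\in B_v$, and put $v'=\gamma v$. Then $\gamma\in\Xi(v,v')$ and $\gamma x_a(v)=x_{a'}(v')$. By ($\ast\ast$) we have $a=a'$, and (L2) applied to $k^{-1}\gamma$ gives $\gamma\in L_a$. Thus the copies are embedded and disjoint.
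\end{proof}

\section{The \texorpdfstring{$1$}{1}-cusped manifolds}\label{sec:proof}

We use two operations on embedded copies. To \emph{exchange} two isometric copies is to cut along both and glue the positive side of each to the negative side of the other. To \emph{twist} a copy of $S$ is to cut along it and reglue by $f_2$ or $f_2^{-1}$.

The gluing maps extend to isometries of neighborhoods, so the result is a hyperbolic manifold of finite volume. On the cusps, the operations cut the sections along fibers and reglue them by isometries of $\TT$. Horospheres with fibers of equal volume are matched, so the result is complete, and its cusp sections are $\TT$-bundles over circles. The gluing maps of the fibers have linear part $f_2^{\pm1}$ for a twist, and $h^{\pm1}$ for an exchange of $S^0$ with $hS^0$. They have trivial linear part for an exchange of $S^0$ with $g_jS^0$, or of two copies of $S$.

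We prove Theorem~\ref{thm:main} in the following stronger form.

\begin{thm}\label{thm:free}
For every $b\ge1$ there are a $1$-cusped hyperbolic $(n+1)$-manifold $M$ with cusp type $N_f$ and an epimorphism from $\pi_1M$ to the free group on $t,x_1,\dots,x_b$, whose restriction to the cusp group is the projection $\pi_1N_f\to\langle t\rangle$ given by the fibration.
\end{thm}
\begin{proof}
Single out four cusps $c_1,\dots,c_4$ of class $1$ in $M_Q$. We apply Proposition~\ref{prop:embed} to the following copies.
\begin{enumerate}
\item A copy of $S$ ending in $c_1$.
\item A copy of $S^0$ and one of $hS^0$. Their first ends lie in $c_2$, with opposite co-orientations. Their second ends lie in $c_3$ and $c_4$ respectively.
\item For each cusp of class $j\ne1$, a copy of $g_jS^0$ with both ends in that cusp, and a partner copy of $S^0$ ending in cusps of class $1$ other than $c_1,\dots,c_4$.
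\item In $c_1$, another $b$ copies of $S^0$ and $4b$ copies of $S$. Each of the $2b$ ends of the former is immediately flanked by its own two copies of $S$.
\item Two \emph{spare} copies of $S$ in each of the pieces into which the ends in (1)--(3) cut the cusps of class $1$; an uncut cusp counts as one piece.
\end{enumerate}
There is room for all this far enough along the sequence of quotients. Indeed, the cusps of class $1$ are at least five, they have equal lengths tending to infinity, and their total length is proportional to $|Q|$. On the other hand, the total number of cusps is $o(|Q|)$.

Twist the copy (1), and exchange the pairs in (2) and (3). The cusp $c_1$ acquires monodromy with linear part $f_2^{\pm1}$. The cusp $c_2$ is cut into two bands, one bounded by two positive sides and one by two negative sides. They close up into a single cusp, along which we pass twice from $S^0$ to $hS^0$. Its linear monodromy is therefore $h^{\pm2}$. The cusps $c_3$ and $c_4$ merge into one with linear monodromy $hh^{-1}=1$. All other cusps have trivial linear monodromy.

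Every cusp now contains a piece of class $1$, hence two spare copies of $S$. Since $S$ has a single end, exchanging spare copies in two different cusps merges these cusps and affects no other. We merge all the cusps in a chain, and let $M$ be the component containing the remaining cusp. Its linear monodromy is $f_2^{\pm1}h^{\pm2}$, which equals $f^{\pm1}$ for one of the two choices of the twist. Translations of $\TT$ are isotopic to the identity, so the cusp type is $N_f$.

Finally, $\pi_1M$ surjects onto the fundamental group of the graph dual to the $4b$ copies of $S$ in (4). The base circle of the cusp crosses each edge exactly once, so it represents a member of a free basis, while the fiber maps trivially. The circle is cut into $4b$ arcs, which together meet every complementary region. Each of the $b$ copies of $S^0$ in (4) is connected, so it puts two of these arcs in the same region. The graph thus has at most $3b$ vertices, and its fundamental group has rank at least $b+1$.
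\end{proof}

\section{Lots of manifolds}\label{sec:lots}

The free quotient in Theorem~\ref{thm:free} gives the remaining results.

\begin{thm}\label{thm:groups}
Let $G$ be a finite group and $G_0<G$ a cyclic subgroup whose order is prime to that of $f$. There is a hyperbolic $(n+1)$-manifold with all cusps of type $N_f$, on which $G$ acts freely by isometries, whose set of cusps is $G/G_0$ as a $G$-set.
\end{thm}
\begin{proof}
Choose a power $f'$ of $f$ with $(f')^{|G_0|}=f$, and apply Theorem~\ref{thm:free} to $f'$ with $b=|G|$. Send $t$ to a generator of $G_0$, and the $x_i$ onto $G$. The associated regular cover has cusp set $G/G_0$. Each cusp section is the cyclic cover of $N_{f'}$ of degree $|G_0|$ along the base, which is $N_f$.
\end{proof}

\begin{cor}\label{cor:double}
Every flat torus bundle is the cusp type of cusp-transitive manifolds with any given positive number of cusps. It is also the cusp type of manifolds with arbitrarily many cusps, on which the isometry group acts doubly transitively.
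\end{cor}
\begin{proof}
For the first claim take $G_0=1$. For the second take $G=\mathbb F_q\rtimes\mathbb F_q^\times$ and $G_0=\mathbb F_q^\times$, where $q-1$ is prime to the order of $f$. This holds for $q=2^p$ with $p$ any large prime, since the numbers $2^p-1$ are pairwise coprime.
\end{proof}

\begin{thm}\label{thm:lots}
For every $f$ there is $c>0$ such that, for large $V$, there are at least $V^{cV}$ isometry classes of $1$-cusped hyperbolic $(n+1)$-manifolds with cusp type $N_f$ and volume at most $V$.
\end{thm}
\begin{proof}
Take $M$ as in Theorem~\ref{thm:free} with $b=1$, and let $d\equiv1$ modulo the order of $f$. Send $t$ to the cycle $(1\,2\,\cdots\,d)$, and $x_1$ to any permutation. The stabilizers of $1$ are $d!$ distinct subgroups of index $d$ in $\pi_1M$. Each defines a $1$-cusped cover with cusp type $N_f$.

We count isometry classes as in~\cite{GHH}. The maximal cusps of all these covers lift to the same horoball packing of $\HH$. The symmetry group of this packing is discrete, so it contains $\pi_1M$ with some finite index $i$. Isometric covers correspond to subgroups that are conjugate in it, and each of our subgroups has at most $id$ conjugates there. So we have at least $(d-1)!/i$ isometry classes of volume $d\cdot\mathrm{vol}(M)$, and Stirling's formula concludes the proof.
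\end{proof}

\end{document}
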